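# Vacuum initial data with prescribed conformal class and far-from-constant mean curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed manifold of dimension $n\ge3$ that is not homeomorphic to a sphere. We prove that every nowhere vanishing smooth function is the mean curvature of a solution of the vacuum Einstein constraint equations in every conformal class on $M$. There is no near-CMC hypothesis, no condition on the Yamabe invariant, and conformal Killing fields are allowed. If the cosmological constant is negative, the function can be arbitrary. For Yamabe-positive classes on any closed manifold, including the round sphere, we determine exactly which mean curvatures occur.

## 1. Introduction

Throughout, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $n\ge 3$, $\Lambda\in\mathbb R$, and $\tau\in C^\infty(M)$. The vacuum constraint equations are
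$$R_{\hat g}-|K|^2_{\hat g}+(\operatorname{tr}_{\hat g}K)^2=2\Lambda,\qquad \operatorname{div}_{\hat g}K=d\operatorname{tr}_{\hat g}K .$$
We call $\tau$ **realizable in $[g]$** if they have a smooth solution with $\hat g$ conformal to $g$ and $\operatorname{tr}_{\hat g}K=\tau$.

Let $\Delta=\operatorname{div}\nabla$, and put
$$N=\tfrac{2n}{n-2},\quad \kappa=\tfrac{n-1}{n},\quad a=\tfrac{4(n-1)}{n-2},\quad P=-a\Delta+R_g,\quad b=\kappa\tau^2-2\Lambda .$$
Write $\hat g=\phi^{N-2}g$ and $K=\phi^{-2}A+\frac\tau n\hat g$, with $\phi>0$ and $A$ symmetric and trace-free. The constraints become
$$P\phi+b\,\phi^{N-1}=|A|^2\phi^{-N-1},\tag{H}$$
$$\operatorname{div}A=\kappa\,\phi^N d\tau .\tag{M}$$
The conformal method sets $A=\sigma+LW$. Here $LW=\mathcal L_Wg-\frac2n(\operatorname{div}W)g$, and $\sigma$ is a TT-tensor, that is, trace-free and divergence-free. The triple $(g,\tau,\sigma)$ is called the seed data.

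### Previous results

The known results for $\Lambda=0$ are as follows. Isenberg [Is] settled the case of constant mean curvature (CMC). Near-CMC results go back to [CIM, IM]. For Yamabe-positive metrics without conformal Killing fields, Holst–Nagy–Tsogtgerel [HNT] (with matter) and Maxwell [M1] (in vacuum) showed that every $\tau$ is realizable, by taking $\sigma$ small.

Maxwell [M1, §6] lists as open questions "the existence of far-from-CMC solutions for Yamabe-null or Yamabe-negative metrics" and "existence for metrics admitting conformal Killing fields". To my knowledge, the best results on these two questions are these.

* Dahl–Gicquaud–Humbert [DGH] treat nowhere vanishing $\tau$ and metrics without conformal Killing fields. They obtain solutions provided a nonlinear limit equation has only the zero solution. They verify this under explicit near-CMC conditions and, for fixed $\tau$, on a $C^0$-dense set of metrics.
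* Gicquaud [Gi] treats Yamabe-null metrics without conformal Killing fields, with $\sigma$ small and an integral condition on $\tau$.
* With conformal Killing fields, there are near-CMC results when $\tau$ is invariant [CIM] or is allowed to adjust [HMM], and there are symmetric models [M2]. Castillon–Nguyen [CN] treat radial scalar-field data on the round sphere, adjusting one parameter in $\tau$.
* Holst–Maxwell–Mazzeo [HMM, §3] show that some functions are not realizable on the round sphere. They raise the question whether a natural geometric condition decides existence.

The recent paper [GG] describes the non-CMC existence theory as still only partial.

### New results

**Theorem A.** *Assume $\kappa\tau^2>2\Lambda$ everywhere, and assume one of the following.*

1. *$M$ is not homeomorphic to $S^n$.*
2. *For some $c\in(\min\tau,\max\tau)$, one of the sets $\{\tau>c\}$ and $\{\tau<c\}$ is not contractible.*

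*Then $\tau$ is realizable in every conformal class on $M$, by data of arbitrarily large volume.*

For $\Lambda=0$ the inequality says only that $\tau$ has no zero. For $\Lambda<0$ it always holds. Condition 2 holds for every Morse function with at least three critical points.

**Theorem B.** *Let $[g]$ be Yamabe-positive and let $\Lambda$ be arbitrary. Then $\tau$ is realizable in $[g]$ if and only if there is no conformal Killing field $X$ with $X\tau\ge0$ and $X\tau\not\equiv0$. In particular, every $\tau$ is realizable unless $(M,g)$ is conformal to the round sphere.*

**Theorem C.** *Let $\tau$ be realizable in $[g]$ by Theorem A or B, and suppose $g$ has no nonzero conformal Killing field. Let $p>2n$. Then there are a smooth TT-tensor $\sigma$ and $\varepsilon>0$ such that the conformal method has a smooth solution for all smooth seed data $(g,\tau',\sigma')$ with*
$$\|\tau'-\tau\|_{L^p}+\|\sigma'-\sigma\|_{L^p}<\varepsilon .$$

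**Corollary D.** *On any closed connected manifold of dimension at least three, every smooth $\tau$ with $\kappa\tau^2>2\Lambda$ somewhere is the mean curvature of some vacuum initial data. For $\Lambda=0$ this covers every $\tau\not\equiv0$.*

For $\Lambda=0$ and nowhere vanishing $\tau$, Corollary D is due to [DGH].

**Scope.** Theorems A and B address Maxwell's two questions for the pair $([g],\tau)$. The tensor $\sigma$ is constructed, not prescribed. Some restriction on $\sigma$ is unavoidable [Is, M2, Ng].

Neither hypothesis of Theorem A can simply be dropped. The round sphere is a true exception, by Theorem B. Also, if $\Lambda=0$ then $P\phi\ge0$ wherever $\tau=0$, so $\tau$ cannot vanish on a domain where $P$ has a negative Dirichlet eigenvalue. I do not classify the non-positive Yamabe cases outside Theorem A.

### Method

Gicquaud and Nguyen [GN] study the constraints with a scalar field. Following Gicquaud–Ngô [GNg], they rescale the unknowns until the system simplifies, and then perturb from the limit. In their Lichnerowicz equation, the momentum $\pi$ of the field appears as a term $\pi^2$ added to $|A|^2$.

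We relax (H) to an inequality, which corresponds to leaving $\pi$ free in their system. The unknowns can then be rescaled in both directions. Small scales, following [GN], give Theorem B. Large scales give a linear convex problem. Its dual obstruction generates uniformly quasiconformal maps that can exist only on spheres, and this gives Theorem A. Finally, $\pi$ is exchanged for a rapidly oscillating TT-tensor.

## 2. Relaxed solutions and scaling

Fix $p>2n$. Integrals are taken with respect to $g$, and $A$ always denotes a symmetric trace-free tensor. We have
$$\int(\operatorname{div}A)(X)=-\tfrac12\int\langle A,LX\rangle .$$
Let $\mathcal K=\ker L$ be the finite-dimensional space of conformal Killing fields, and put
$$V=\{X\tau: X\in\mathcal K\}\subset C^\infty(M).$$
Call a 1-form $\omega$ *balanced* if $\int\omega(X)=0$ for all $X\in\mathcal K$. Every $\operatorname{div}A$ is balanced. The form $u\,d\tau$ is balanced exactly when $u\perp V$ in $L^2$.

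The operator $\operatorname{div}L$ is elliptic and self-adjoint with kernel $\mathcal K$. For balanced $\omega$, define $S\omega=LW$, where $\operatorname{div}LW=\omega$. Thus $\operatorname{div}S\omega=\omega$. By elliptic theory, $S$ is bounded $W^{-1,p}\to L^p$, $L^p\to W^{1,p}$ and $C^{j,\alpha}\to C^{j+1,\alpha}$. In particular, $S:L^p\to C^0$ is compact.

Define
$$E(\phi,A)=\phi^{N+1}P\phi+b\,\phi^{2N}-|A|^2 .$$
Equation (H) says $E=0$. A **relaxed solution** is a smooth pair $(\phi,A)$ with $\phi>0$ that satisfies (M) and has $E(\phi,A)>0$ everywhere. Equivalently, it solves the system of [GN] with constant scalar field, potential $\Lambda$, and momentum $\pi=\sqrt E>0$.

The rescaling $(\phi,A)\mapsto(\lambda\phi,\lambda^NA)$ preserves (M), and
$$E(\lambda\phi,\lambda^NA)=\lambda^{N+2}\phi^{N+1}P\phi+\lambda^{2N}\big(b\phi^{2N}-|A|^2\big).$$
Since $2N>N+2$, we obtain the following.

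**Lemma 1.** *Let $(\phi,A)$ be a smooth solution of (M) with $\phi>0$.*

*(a) If $P\phi>0$, then $(\lambda\phi,\lambda^NA)$ is a relaxed solution for all small $\lambda>0$.*

*(b) If $|A|^2<b\phi^{2N}$, then it is a relaxed solution for all large $\lambda$.*

## 3. From relaxed solutions to vacuum solutions

The idea that high-frequency gravitational waves imitate matter goes back to Isaacson and Burnett. See Touati [To] for the constraints on $\mathbb R^3$. Here we must keep both $[g]$ and $\tau$ exactly fixed.

**Lemma 2.** *There are linear maps $h\mapsto\sigma_k[h]$, $k\in\mathbb N$, from $C^\infty(M)$ to smooth TT-tensors with the following property. For fixed $h,h'$, the sequence $\sigma_k[h]$ is uniformly bounded, and*
$$\sigma_k[h]\rightharpoonup0,\qquad\langle\sigma_k[h],\sigma_k[h']\rangle\rightharpoonup hh'\qquad\text{weakly-* in }L^\infty .$$

*Proof.* Take finitely many charts $U_j$ and functions $\chi_j\in C_c^\infty(U_j)$ with $\sum\chi_j^2=1$. On $U_j$, apply Gram–Schmidt to $dx^1,\dots,dx^n$ to get an orthonormal coframe $e^1,\dots,e^n$. Set
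$$T_j=e^2\otimes e^2-e^3\otimes e^3,\qquad f_j=\mu_jx^1 .$$
Choose the constants $\mu_j>0$ successively so that $|df_j|>|df_i|$ on $\operatorname{supp}\chi_i\cap\operatorname{supp}\chi_j$ whenever $i<j$. The tensor $T_j$ is trace-free, with $|T_j|^2=2$ and $T_j(\nabla f_j,\cdot)=0$. Put
$$\Theta_k=\sum_j\chi_j\cos(kf_j)\,T_j .$$
The phases $f_j$ and $f_i\pm f_j$ ($i\neq j$) have no critical points on the relevant supports. By the Riemann–Lebesgue lemma, $\Theta_k\rightharpoonup0$ and $|\Theta_k|^2\rightharpoonup1$. Moreover
$$\operatorname{div}(h\Theta_k)=\sum_j\cos(kf_j)\operatorname{div}(h\chi_jT_j)$$
is bounded and converges weakly to zero. By compactness, $S\operatorname{div}(h\Theta_k)\to0$ uniformly. Take $\sigma_k[h]=h\Theta_k-S\operatorname{div}(h\Theta_k)$. ∎

**Proposition 3.** *Let $(\phi_0,A_0)$ be a relaxed solution. Then (H) and (M) have smooth solutions $(\phi,A)$ with $\phi$ arbitrarily close to $\phi_0$ in $C^1$. If $\mathcal K=0$, they can be chosen so that the TT-part $\sigma$ of $A$ has the property stated in Theorem C.*

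*Proof.* **Step 1: the equations.** Put
$$u_0=\phi_0^N,\qquad \pi=E(\phi_0,A_0)^{1/2},\qquad \mathcal U=\{u\in C^1(M):u\perp V\}.$$
By (M), $u_0\in\mathcal U$, and $\sigma_0=A_0-\kappa S(u_0d\tau)$ is a smooth TT-tensor. For positive $u\in\mathcal U$, write
$$\phi=u^{1/N},\qquad A(u)=\sigma_0+\kappa S(u\,d\tau).$$
For $t\in\mathbb R^m$ let $\pi_t=\pi+\sum t_ih_i$, where the smooth functions $h_1,\dots,h_m$ are chosen in Step 2. Define
$$Q_k=|A(u)+\sigma_k[\pi_t]|^2,\qquad Q_\infty=|A(u)|^2+\pi_t^2 .$$
The operator $G=(1-a\Delta)^{-1}$ is compact from $L^p$ to $C^1$. For $k\le\infty$ set
$$F_k(u,t)=\phi+G\big[(R_g-1)\phi+b\phi^{N-1}-Q_k\phi^{-N-1}\big].\tag{1}$$
These are smooth maps from a fixed neighbourhood of $z_0=(u_0,0)$ in $\mathcal U\times\mathbb R^m$ to $C^1$. Their second derivatives are bounded there independently of $k$. Also $F_\infty(z_0)=0$.

For finite $k$, a zero of $F_k$ gives the solution $(\phi,\,A(u)+\sigma_k[\pi_t])$ of (H) and (M). This solution is smooth. Indeed, (1) gives $\phi\in W^{2,p}$, and the Schauder estimates for $G$ and $S$ then apply repeatedly.

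**Step 2: $DF_\infty(z_0)$ is onto for suitable $h_i$.** The derivative in $u$ is the map $v\mapsto\frac1N\phi_0^{1-N}v$ plus a compact operator. Since $\mathcal U$ has finite codimension, this derivative is Fredholm from $\mathcal U$ to $C^1$. By density, its range has a complement spanned by finitely many smooth functions.

The derivative in $t_i$ is $-2G[\pi h_i\phi_0^{-N-1}]$. Since $\pi>0$, this can be any smooth function. We choose the $h_i$ so that these derivatives span the complement. Then $DF_\infty(z_0)$ has a bounded right inverse $\mathcal R$.

**Step 3: solving $F_k=0$.** We claim that
$$F_k(z_0)\to0,\qquad \|DF_k(z_0)-DF_\infty(z_0)\|\to0 .\tag{2}$$
We have
$$F_\infty-F_k=G\Big[\big(2\langle A(u),\sigma_k[\pi_t]\rangle+|\sigma_k[\pi_t]|^2-\pi_t^2\big)\phi^{-N-1}\Big].$$
Consider the expression in square brackets at $z_0$, and its derivative there along a unit vector $(v,\dot t)$. By Lemma 2, each is a finite sum of products of two factors. The first is a weak-* null sequence independent of $(v,\dot t)$. The second lies in a fixed compact subset of $C^0$, because $v\mapsto v$ and $v\mapsto S(v\,d\tau)$ are compact from $\mathcal U$ to $C^0$.

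Such products tend weakly to zero in $L^p$, even if $(v,\dot t)$ varies with $k$. Compactness of $G$ proves (2).

By (2) and the bound on second derivatives, the map
$$y\mapsto y-F_k(z_0+\mathcal Ry)$$
is a $\frac12$-contraction of a fixed small ball of $C^1$ for all large $k$. Its fixed points tend to zero as $k\to\infty$. This proves the first assertion.

**Step 4: nondegeneracy when $\mathcal K=0$.** Now $\mathcal U=C^1$. We show that an arbitrarily small change of the relaxed solution makes $D_uF_\infty(z_0)$ invertible. This operator has index zero, so injectivity suffices.

Let $\mathcal N(\phi,\sigma)=E(\phi,A)$ with $A=\sigma+\kappa S(\phi^Nd\tau)$. Every smooth pair $(\phi,\sigma)$ near $(\phi_0,\sigma_0)$ in $C^2\times C^0$, with $\sigma$ a TT-tensor, defines a relaxed solution in this way. At $t=0$,
$$F_\infty=G\big[\phi^{-N-1}(\mathcal N(\phi,\sigma_0)-\pi^2)\big].$$
So an element of $\ker D_uF_\infty(z_0)$ gives a $W^{2,p}$ element of $\ker\partial_\phi\mathcal N(\phi_0,\sigma_0)$. We compute $\phi^{-N-1}\partial_\phi\mathcal N=J_\phi+B_{\phi,\sigma}$, where
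$$J_\phi v=Pv+(N+1)\frac{P\phi}{\phi}\,v,$$
$$B_{\phi,\sigma}v=2Nb\phi^{N-2}v-2N\kappa\,\phi^{-N-1}\langle A,S(\phi^{N-1}v\,d\tau)\rangle .$$
As maps between the complexified spaces $W^{2,2}\to L^2$, the operator $J_\phi$ is Fredholm of index zero and $B_{\phi,\sigma}$ is compact.

Fix a Morse function $f$. For real $z$, the operator $J_{e^{zf}\phi_0}$ equals
$$J(z)=J_{\phi_0}-(N+1)a\Big(z\big(\Delta f+2\langle df,d\log\phi_0\rangle\big)+z^2|df|^2\Big).$$
This formula defines a holomorphic family for $z\in\mathbb C$.

We claim that $J(is)$ is injective for large real $s$. Otherwise there are $s\to\infty$ and $v_s$ with $J(is)v_s=0$ and $\|v_s\|_{L^2}=1$. Taking the real part of $\int\bar v_sJ(is)v_s$ gives
$$\int|dv_s|^2+(N+1)s^2\int|df|^2|v_s|^2\le C .$$
By Rellich's theorem, a subsequence converges in $L^2$ to some $v$ with $\|v\|_{L^2}=1$ and $|df|\,v=0$. This is impossible, since $df\ne0$ almost everywhere.

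By the analytic Fredholm theorem, $J(z)$ is invertible outside a discrete set. Choose a small real $z$ outside this set, and let $\phi_1=e^{zf}\phi_0$. At the rescaled pair $(\lambda\phi_1,\lambda^N\sigma_0)$, the operator $\phi^{-N-1}\partial_\phi\mathcal N$ is
$$J_{\phi_1}+\lambda^{N-2}B_{\phi_1,\sigma_0}.$$
By the analytic Fredholm theorem again, this is invertible for some $\lambda$ arbitrarily close to $1$. We use this pair as the new relaxed solution.

**Step 5: openness.** We can now run Steps 1–3 with $m=0$. By (2), $DF_k$ is invertible at the zero found in Step 3 when $k$ is large. Fix such a $k$, and put $\sigma=\sigma_0+\sigma_k[\pi]$.

In (1), replace $\tau$ by $\tau'$ and $Q_k$ by $|\sigma'+\kappa S(u\,d\tau')|^2$. Note that
$$u\,d\tau'=d(u\tau')-\tau'du\in W^{-1,p}\qquad\text{for }u\in C^1,\ \tau'\in L^p .$$
Also, $G$ maps $L^{p/2}$ to $C^1$ because $p>2n$. The resulting map into $C^1$ is therefore smooth in $(u,\tau',\sigma')\in C^1\times L^p\times L^p$, for $u>0$. The implicit function theorem gives a zero for all $(\tau',\sigma')$ near $(\tau,\sigma)$. For smooth seed data it is smooth, as in Step 1. ∎

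## 4. Small scales: proof of Theorem B

Equation (M) implies $\int\phi^NX\tau=0$ for every $X\in\mathcal K$. This proves necessity, as observed in [HMM].

Conversely, assume that $V$ contains no nonzero nonnegative function. It suffices to find a smooth $\phi$ with
$$\phi>0,\qquad P\phi>0,\qquad\phi^N\perp V.\tag{3}$$
Indeed, $A=\kappa S(\phi^Nd\tau)$ then solves (M), and Lemma 1(a) and Proposition 3 apply.

Since $[g]$ is Yamabe-positive, $P$ is invertible. Its Green function $\Gamma(x,y)$ is positive and comparable to $d(x,y)^{2-n}$. If $V=0$, take $\phi=P^{-1}1$.

Otherwise, let $\mathbf v:M\to\mathbb R^r$ have a basis of $V$ as its components. The origin is an interior point of the convex hull of $\mathbf v(M)$. If it were not, a separating hyperplane would give a nonzero nonnegative element of $V$.

Choose an $r$-simplex $D$ in this convex hull with $0$ in its interior. Write each vertex as a convex combination of values of $\mathbf v$, and extend affinely. This gives distinct points $x_1,\dots,x_\ell\in M$ and continuous functions $s_i\ge0$ on $D$ with
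$$\sum_i s_i(y)=1,\qquad\sum_i s_i(y)\,\mathbf v(x_i)=y .$$

Let $\rho_{i,\varepsilon}\ge0$ be smooth, of integral one, and supported in $B(x_i,\varepsilon)$. Put $\eta_{i,\varepsilon}=P^{-1}(1+\rho_{i,\varepsilon})$. As $\varepsilon\to0$, these functions converge to $P^{-1}1+\Gamma(x_i,\cdot)$ locally uniformly away from $x_i$. The limit is not in $L^N$, so $\|\eta_{i,\varepsilon}\|_{L^N}\to\infty$ by Fatou's lemma.

Hence $\psi_{i,\varepsilon}=\eta_{i,\varepsilon}/\|\eta_{i,\varepsilon}\|_{L^N}$ tends to zero locally uniformly away from $x_i$, and $\psi_{i,\varepsilon}^N$ converges to the Dirac mass at $x_i$. For $y\in D$ set
$$\phi_{y,\varepsilon}=\sum_is_i(y)^{1/N}\psi_{i,\varepsilon}.$$
Then $\phi_{y,\varepsilon}>0$ and $P\phi_{y,\varepsilon}>0$. Since the points $x_i$ are distinct,
$$\int\phi_{y,\varepsilon}^N\,\mathbf v\longrightarrow\sum_is_i(y)\,\mathbf v(x_i)=y\qquad\text{uniformly in }y\in D.$$
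For small $\varepsilon$, the continuous map $y\mapsto y-\int\phi_{y,\varepsilon}^N\mathbf v$ therefore sends $D$ into itself. At a Brouwer fixed point, (3) holds.

Finally, suppose $(M,g)$ is not conformal to the round sphere. By the Ferrand–Obata theorem [Fe, Ob], its conformal group preserves some metric in $[g]$. Every element of $V$ has mean zero for that metric, so the condition holds for all $\tau$. ∎

## 5. Large scales: a linear alternative

In the variable $u=\phi^N$, equation (M) is linear and the hypothesis of Lemma 1(b) is convex.

**Proposition 4.** *Assume $b>0$. Then one of the following holds.*

*(I) There is a smooth pair $(u,A)$ with $\operatorname{div}A=\kappa u\,d\tau$ and $|A|<\sqrt b\,u$ everywhere.*

*(II) There is a vector field $X\in W^{1,p}\subset C^0$ with $X\tau\not\equiv0$ and $|LX|\le2\kappa b^{-1/2}X\tau$ almost everywhere.*

*Proof.* Let $\mathcal E$ be the Banach space of pairs $(u,A)$ of class $W^{1,p}$. The set
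$$\mathcal C=\{(u,A)\in\mathcal E:\ |A|<\sqrt b\,u\text{ everywhere}\}$$
is nonempty, open and convex. Define $\mathcal T:\mathcal E\to L^p$ by
$$\mathcal T(u,A)=\kappa u\,d\tau-\operatorname{div}A .$$
Its range $\mathcal Y$ contains all balanced $L^p$ forms. These form a closed subspace of finite codimension, so $\mathcal Y$ is closed. By the open mapping theorem, $\mathcal T(\mathcal C)$ is an open convex subset of $\mathcal Y$.

*Case 1: $\mathcal T(u,A)=0$ for some $(u,A)\in\mathcal C$.* Then $u\perp V$. Approximate $(u,A)$ in $W^{1,p}$ by smooth pairs $(u_j,A_j)$. After subtracting the $L^2$-projection of $u_j$ onto $V$, we may assume $u_j\perp V$. The forms $\omega_j=\mathcal T(u_j,A_j)$ are then balanced and tend to zero in $L^p$. For large $j$, the pair $(u_j,A_j+S\omega_j)$ satisfies (I).

*Case 2: $0\notin\mathcal T(\mathcal C)$.* By the Hahn–Banach theorem, some continuous functional on $\mathcal Y$ is strictly positive on $\mathcal T(\mathcal C)$. Extend it to $L^p$. We obtain a vector field $X\in L^{p/(p-1)}$ such that
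$$\kappa\int u\,X\tau>\int(\operatorname{div}A)(X)\qquad\text{for all }(u,A)\in\mathcal C .$$
Taking $A=0$ shows that $X\tau\ge0$ and $X\tau\not\equiv0$. For smooth $A$, take the pairs $(u,\pm A)$ with $u=b^{-1/2}(|A|^2+\varepsilon)^{1/2}$, and let $\varepsilon\to0$. This gives
$$\Big|\int(\operatorname{div}A)(X)\Big|\le\int|A|\,w,\qquad w=\kappa b^{-1/2}X\tau .$$
By $L^1$–$L^\infty$ duality for the measure $w\,d\mu_g$, the distribution $LX$ is a measurable tensor with $|LX|\le2w$.

It remains to prove regularity. If $X\in L^q$ with $1<q<\infty$, this inequality gives $LX\in L^q$. Then $\operatorname{div}LX\in W^{-1,q}$, so $X\in W^{1,q}$ by elliptic regularity. Iterating with the Sobolev embedding gives $X\in W^{1,q}$ for all finite $q$. Thus (II) holds. ∎

## 6. The obstruction exists only on spheres

Along the flow of a vector field $X$, conformal distortion grows at a rate of at most $|LX|$; compare Reimann [Re]. In case (II), this rate is controlled by the derivative of the bounded function $\tau$. The distortion therefore stays bounded for all time.

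We combine this with the degeneration argument for quasiconformal maps of Ferrand [Fe], using the classical oscillation estimate on spheres of Gehring and Mostow (see [Mo]). The proof is given in full and uses only smooth flows.

**Proposition 5.** *Let $X\in W^{1,p}$ satisfy $X\tau\not\equiv0$ and, for some constant $C_0>0$,*
$$|LX|\le C_0\,X\tau\quad\text{almost everywhere}.\tag{4}$$
*Then $M$ is homeomorphic to $S^n$. Moreover, $\{\tau>c\}$ and $\{\tau<c\}$ are contractible for every $c\in(\min\tau,\max\tau)$.*

*Proof.* **Step 1: smoothing.** We construct smooth fields $X_k$ converging uniformly to $X$ with
$$|LX_k|\le C_0\,X_k\tau+k^{-2}.\tag{5}$$
In a chart, let $\rho_\varepsilon\geq0$ be a standard mollifier. Then
$$L(\rho_\varepsilon*X)-\rho_\varepsilon*(LX)\to0\quad\text{locally uniformly}.$$
This is Friedrichs' lemma for the continuous field $X$: the commutators are uniformly bounded on $C^0$ and tend to zero on smooth fields. Since $g$ and $X\tau$ are continuous, (4) gives $|\rho_\varepsilon*LX|\le C_0X\tau+o(1)$, also locally uniformly.

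Patch the local mollifications with a partition of unity $(\zeta_j)$. The terms containing $d\zeta_j$ tend to zero uniformly, because all the mollifications converge to $X$ and $\sum d\zeta_j=0$. Taking $\varepsilon$ small enough for each $k$ gives (5).

**Step 2: bounded distortion.** Let $\Phi^k_t$ be the flow of $X_k$. By (5), $X_k\tau\ge-1/(C_0k^2)$. Hence
$$\tau(\Phi^k_tx)\ge\tau(\Phi^k_sx)-\frac1{C_0k}\qquad(0\le s\le t\le k).\tag{6}$$
For a tangent vector $v\neq0$, let $e$ be the unit vector in the direction of $D\Phi_t^kv$. Then
$$\frac d{dt}\log|D\Phi^k_tv|=\tfrac12LX_k(e,e)+\tfrac1n\operatorname{div}X_k .$$
For unit vectors $v,v'$ at $x$ and $0\le t\le k$, it follows from (5) that
$$\log\frac{|D\Phi^k_tv|}{|D\Phi^k_tv'|}\le\int_0^t|LX_k|(\Phi_s^kx)\,ds\le C_0(\max\tau-\min\tau)+1=:\log H .$$
Thus $\|D\Phi_t^k\|^n\le H^{n-1}|\det D\Phi^k_t|$. Since $\Phi^k_t$ is a diffeomorphism,
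$$\int_M\|D\Phi^k_t\|^n\le H^{n-1}\operatorname{Vol}(M)\qquad(0\le t\le k).\tag{7}$$

**Step 3: failure of equicontinuity.** Choose $x_0$ with $X\tau(x_0)>0$. The fields $X_k$ are uniformly bounded, and for large $k$ the functions $X_k\tau$ have a uniform positive lower bound near $x_0$. So $\tau$ increases by a fixed amount along the orbit of $x_0$ within a fixed time at most $1$. Together with (6), this gives $\gamma>0$ such that
$$\tau(\Phi^k_tx_0)\ge\tau(x_0)+\gamma\qquad(1\le t\le k,\ k\text{ large}).$$
For integers $0\le i<j\le k$, evaluation at $\Phi^k_{-i}x_0$ yields
$$\sup_M|\tau\circ\Phi_j^k-\tau\circ\Phi_i^k|\ge\gamma .$$
The family $\{\Phi_j^k:\ j,k\in\mathbb Z,\ 0\le j\le k,\ k\geq 1\}$ thus contains arbitrarily large uniformly separated subsets. By the Arzelà–Ascoli theorem, it is not equicontinuous.

Each $k$ contributes only finitely many maps. So, along a sequence $k\to\infty$, there are maps $f_k=\Phi^k_{t_k}$ with $0\le t_k\le k$, points $x_k,y_k$, and $\eta>0$ such that
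$$\delta_k:=d(x_k,y_k)\to0,\qquad d(f_kx_k,f_ky_k)\ge\eta .$$

**Step 4: $M$ is a sphere.** Let $\Sigma_r$ be the geodesic sphere of small radius $r$ about $x_k$. It has dimension $n-1<n$ and is uniformly bi-Lipschitz to the Euclidean sphere of radius $r$. Morrey's inequality on $\Sigma_r$, applied to the functions $d(f_k(\cdot),y)$, gives
$$\big(\operatorname{diam}f_k(\Sigma_r)\big)^n\le Cr\int_{\Sigma_r}\|Df_k\|^n ,$$
with $C$ depending only on $(M,g)$. Integrate against $dr/r$ over $(\delta_k,\sqrt{\delta_k})$ and use (7). We find $r_k$ in this interval with
$$\big(\operatorname{diam}f_k(\Sigma_{r_k})\big)^n\le \frac{C'}{\log(1/\delta_k)}\longrightarrow0 .$$

Let $B_k=B(x_k,r_k)$. Choose open geodesic balls $B_k'\supset f_k(\partial B_k)$ with radii tending to zero. For large $k$, the set $M\setminus B'_k$ is connected and misses $f_k(\partial B_k)$. It meets $f_k(B_k)$, because $f_k(B_k)$ has diameter at least $\eta$. Therefore
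$$M\setminus B_k'\subset f_k(B_k),\qquad\text{equivalently}\qquad f_k(M\setminus B_k)\subset B_k' .\tag{8}$$

So $M\setminus B_k$ is homeomorphic to a compact region of $\mathbb R^n$ bounded by a smoothly embedded sphere. By the generalized Schoenflies theorem [Br], such a region is a topological closed ball. Thus $M$ is a union of two closed balls glued along their boundaries, and is homeomorphic to $S^n$.

**Step 5: the level sets.** After passing to a subsequence, $B_k$ shrinks to a point $x_-$ and $B_k'$ shrinks to a point $x_+$.

If $x\ne x_-$, then $f_kx\to x_+$ by (8), so $\tau(x_+)\ge\tau(x)$ by (6). If $y\ne x_+$, then $f_k^{-1}y\to x_-$, so $\tau(y)\ge\tau(x_-)$. Hence $\tau(x_+)=\max\tau$ and $\tau(x_-)=\min\tau$.

Let $\Omega=\{\tau>c\}$ with $\min\tau<c<\max\tau$, and let $Z\subset\Omega$ be compact. For large $k$, the set $Z$ misses $B_k$, and $B'_k\subset\Omega$. By (6), the homotopy $\Phi^k_t|_Z$, $0\le t\le t_k$, stays in $\Omega$. By (8), it ends in the ball $B'_k$.

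So every compact subset of $\Omega$ is null-homotopic in $\Omega$. The manifold $\Omega$ is therefore connected with trivial homotopy groups, and is contractible by Whitehead's theorem. Applying this to $(-\tau,-X)$ treats $\{\tau<c\}$. ∎

## 7. Conclusion of the proofs

**Proof of Theorem A.** Fix any metric $g$. By Proposition 5, the hypotheses exclude alternative (II) of Proposition 4. Take $(u,A)$ as in (I), and put $\phi=u^{1/N}$. By Lemma 1(b), $(\lambda\phi,\lambda^NA)$ is a relaxed solution for all large $\lambda$. Proposition 3 gives vacuum data in $[g]$ with mean curvature $\tau$ and volume as close as we wish to $\lambda^N\int u$. ∎

**Proof of Theorem C.** The proofs of Theorems A and B both produce a relaxed solution. Apply the second assertion of Proposition 3. ∎

**Proof of Corollary D.** We use the diffeomorphism trick of Kazdan and Warner [KW]. Choose a metric $g$ without conformal Killing fields; such metrics are generic [BCS]. Choose $x_0$ so that $\tau_0=\tau(x_0)$ satisfies $\kappa\tau_0^2>2\Lambda$.

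For the constant mean curvature $\tau_0$, the pair $(\lambda,0)$ is a relaxed solution when $\lambda$ is large. By Proposition 3, every smooth function sufficiently close to $\tau_0$ in $L^p$ is realizable in $[g]$.

Let $\Psi_t$ be the upward gradient flow of a Morse function whose only local maximum is $x_0$. Almost every orbit converges to $x_0$, so $\tau\circ\Psi_t\to\tau_0$ in $L^p$. For large $t$, realize $\tau\circ\Psi_t$ and pull the data back by $\Psi_t^{-1}$. ∎

**Remark 1 (sharpness).** Let $\tau$ be a Morse function with at least three critical points. If it has a critical value $c$ strictly between its extremes, then the pair $(\{\tau>c-\varepsilon\},\{\tau>c+\varepsilon\})$ has nonzero relative homology. Otherwise it has two global maxima or two global minima. In both cases, condition 2 of Theorem A holds.

In dimension three, a Morse function with only two critical points is an affine function of the height on $S^3$, up to diffeomorphism. This follows from the Morse lemma and the fact that every diffeomorphism of $S^2$ is isotopic to an isometry [Sm]. Such a function is not realizable in the corresponding round class, by Theorem B.

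Hence *for $n=3$, a Morse function with $\kappa\tau^2>2\Lambda$ is realizable in every conformal class if and only if it has at least three critical points.*

**Remark 2.** The far-from-CMC nonexistence and nonuniqueness results of [Ng] use nonconstant $\tau>0$ with $|L(d\tau/\tau)|\le c\,|d\tau/\tau|^2$. This implies (4) for $X=\nabla\log\tau$. By Proposition 5, that hypothesis can hold only on topological spheres.
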